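\documentclass{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\d{\delta}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\qp{{\mathbb Q}_p}
\def\zp{{\mathbb Z}_p}
\def\cp{{\mathbb C}_p}
\def\qb{\overline{\mathbb Q}}
\def\V{{\mathbb V}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cA{{\mathcal A}}
\def\fm{{\mathfrak m}}
\def\fh{{\mathfrak h}}
\def\fg{{\mathfrak g}}
\def\fs{{\mathfrak s}}
\def\End{\operatorname{End}}
\def\Gal{\operatorname{Gal}}
\def\codim{\operatorname{codim}}
\def\pr{\operatorname{pr}}

\begin{document}
\title{Arithmetic differential equations and the Zilber--Pink conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a Hodge generic subvariety, of any dimension, of the moduli space
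of principally polarized abelian varieties. We prove that there is an $N$
such that, for every prime $p$, the Zilber--Pink conjecture holds for the
points of $Z$ with good reduction, bounded ramification and residue degree
at least $N$ at $p$. It follows that the conjecture holds for integral points
over finitely ramified pro-$\ell$ extensions of number fields. These results
come from a local theorem valid for smooth projective families, which
also applies to algebraic cycles on hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main results}
Let $R=W(\overline{\mathbb F}_p)$, with Frobenius $\phi$, and let
$\d a=(\phi(a)-a^p)/p$. Buium introduced equations in
$a,\d a,\d^2a,\ldots$ as an arithmetic counterpart of differential equations
\cite{bu95}, and used them to give an explicit form of the Manin--Mumford
conjecture \cite{bu96}. Buium, Ralph and Simanca \cite{brs} showed that the
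theory degenerates on $\zp$. There every analytic function is an arithmetic
differential operator, so any disc is the solution set of an equation. They
also observed that the situation over $R$ is entirely different.

We show that this contrast governs unlikely intersections in Shimura
varieties. Such intersections satisfy an overdetermined system of arithmetic
differential equations, and outside a proper subvariety this system can only
be solved over one finite extension of $\zp$.

Fix $n\geq 3$, and let $\cA_{g,n}$ be the moduli scheme over $\Z[1/n]$ of
principally polarized abelian varieties of dimension $g$ with level $n$
structure. Let $k\subset\qb\subset\C$ be a number field and
$Z\subset \cA_{g,n}\otimes k$ a geometrically irreducible subvariety. Let $S$
be the smallest special subvariety containing $Z$, and $G$ its generic
Mumford--Tate group.

\begin{definition}
A point of $Z(\qb)$ is {\it atypical} if it lies on a special subvariety
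$Y\subset S$ with $\dim Y+\dim Z<\dim S$. \qed
\end{definition}

The Zilber--Pink conjecture, in the form given by Pink \cite{pink}, says that
the atypical points are not Zariski dense in $Z$. For a finite place $v$ of
$\qb$, write $e_v(x)$ and $f_v(x)$ for the ramification index and the residue
degree of $k(x)/k$ at $v$. Our main result is the following.

\begin{theorem}\label{main}
Assume that $G^{\rm ad}$ is $\Q$-simple, as is the case when $Z$ is Hodge
generic in $\cA_{g,n}$, or that $Z$ is a curve. There is an integer $N$,
depending only on $Z_{\C}$, with the following property. For every finite
place $v\nmid n$ and every $e\geq 1$, the atypical points $x$ that have good
reduction at $v$ and satisfy
$$
e_v(x)\leq e\, ,\qquad f_v(x)\geq N
$$
are not Zariski dense in $Z$.
\end{theorem}

Thus, for points of good reduction, the conjecture over the maximal unramified
extension of $k_v$ reduces to the conjecture over a single finite extension,
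whose degree does not depend on $v$. Nothing is assumed about the reduction of
$Z$ or of the special subvarieties, or about Newton polygons. The choices $n=3$
and $n=4$ together cover all primes. The theorem applies, for example, to the
Jacobians with real multiplication in any genus $g\geq 7$.

Using finitely many places at once, we obtain a case of the conjecture in
which no condition on residue degrees remains.

\begin{theorem}\label{tower}
Let $Z$ be as in Theorem \ref{main}, and let $P$ be a finite set of places of
$k$. Let $L/k$ be a Galois extension, unramified outside $P$, whose Galois
group has an open pro-$\ell$ subgroup for some prime $\ell$. Then the atypical
points of $Z(L)$ with good reduction outside $P$ are not Zariski dense in $Z$.
\end{theorem}

Here $L$ may be any finitely ramified $\ell$-adic Lie extension, or the
maximal pro-$\ell$ extension unramified outside $P$. If $Z$ is complete, then
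after enlarging $P$ the condition of good reduction is automatic.

Theorem \ref{main} is deduced from a local statement, Theorem \ref{local},
about the fibres of a smooth projective family on which inertia has unusually
small image. That statement does not involve Shimura varieties, and it also
gives:

\begin{theorem}\label{hyper}
Let $m\geq 2$ and $d\geq 6$. There is an integer $N$ such that for every prime
$p$ there is a proper closed subset $\Delta$ of the space of hypersurfaces of
degree $d$ in ${\mathbb P}^{2m+1}_{\cp}$ with the following property. Let
$X\notin\Delta$ be a hypersurface that is smooth over $R$. Suppose that
$X_{\cp}$ carries an algebraic $m$-cycle whose class is not a rational multiple
of that of a linear section. Then $X$ is projectively equivalent over $\cp$ to
its conjugate $X^{\phi^f}$ for some $1\leq f<N$.
\end{theorem}

\begin{remark}
We do not prove the full conjecture. Points of bad reduction, of unbounded
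ramification, or of small residue degree are not treated, and the exceptional
closed subsets depend on $p$ and are not effective. In Theorem \ref{local} the
points of small residue degree are a true exception; see Remark \ref{sharp}.
For a product $Z=Z_1\times S_2$ with $S_2$ special, large residue degree can
come from the second coordinate alone. This is the reason for the hypothesis
on $G$. Theorem \ref{local} covers all $Z$, with a condition on each simple
factor. \qed
\end{remark}

\subsection{Earlier work}
For abelian varieties over $\qb$, the Zilber--Pink conjecture is proved in the
recent preprint \cite{oa}. For Shimura varieties much less is known. There are
results on special points \cite{tsim}, on Hecke orbits \cite{ry}, on
subvarieties not defined over $\qb$ \cite{bd}, and on curves \cite{hp,do},
including Papas's theorem for all curves in $Y(1)^3$ \cite{papas}. Baldi,
Klingler and Ullmo \cite{bku} control the atypical loci of positive period
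dimension for general variations of Hodge structure, and in particular for
hypersurfaces. Isolated points lie outside the scope of their results, and they
are the issue in Theorems \ref{main} and \ref{hyper}.

The closest work in method concerns abelian varieties. Dogra and Pandit
\cite{dp} use arithmetic jet spaces and functional transcendence to bound the
degrees of atypical points on curves. Dogra and Saha \cite{ds} study unramified
points on subvarieties of abelian varieties, and pass from jet spaces to
Noetherian rigid spaces for that purpose. We make a similar use of
Noetherianity. The use of Frobenius conjugates in such problems goes back to
Buium \cite{bu96} and Hrushovski \cite{hr}. From Lawrence and Venkatesh
\cite{lv} we take the transfer of the Ax--Schanuel theorem \cite{bt} to
$p$-adic period maps, and the principle that a large residue field makes
Frobenius a strong constraint.

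Our argument runs as follows. If $x$ is atypical, crystalline Frobenius moves
the Hodge flags of $r$ conjugates of $x$ into one vector space, where they are
all split by one small Lie algebra. The number of parameters of this algebra
does not grow with $r$, while the number of conditions does. By Ax--Schanuel,
the conjugates must then be linked by correspondences that preserve a factor of
the variation of Hodge structure. A rigidity lemma shows that such
correspondences can link only boundedly many points. No heights and no bounds
on Galois orbits are used.

\subsection{Structure of the paper}
In \S 2 we collect facts on period maps and prove a dimension estimate. The
$p$-adic input is in \S 3. In \S 4 we study the monodromy of subvarieties of
$Z^N$. The local theorem is stated and proved in \S 5, and Theorems
\ref{main}, \ref{tower} and \ref{hyper} are deduced from it in \S 6.

\section{Period maps}
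If $F$ is a decreasing filtration, or {\it flag}, on a vector space $H$, the
tangent space at $F$ to the flag variety is $\End H/F^0\End H$. For a subspace
${\mathfrak a}\subset\End H$, we write ${\mathfrak a}F$ for its image in this
tangent space. A {\it grading} of $F$ is a semisimple $\eta\in \End H$ with
integer eigenvalues such that $F^j=\bigoplus_{i\geq j}\ker(\eta-i)$ for all $j$.

In this section $Z$ is a smooth connected complex variety with a polarizable
variation of $\Z$-Hodge structure $\V$ of rank $h$. Let $(V,\nabla,F)$ be the
associated algebraic filtered bundle, and $M$ the identity component of the
Zariski closure of the monodromy group. We use the following standard facts
\cite{de71,an,cmsp}.
\begin{enumerate}
\item[(H1)] The group $M$ is semisimple, and normal in the generic
Mumford--Tate group. Its Lie algebra forms a subvariation
$\fm\subset \End\V_{\Q}$, whose rational ideals are Hodge substructures.
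\item[(H2)] Parallel transport of $F$ to a base point defines a multivalued
period map $\Psi$ with values in the orbit $\check D=M(\C)\cdot F$. The map
$F\mapsto F^0\fm$ identifies $\check D$ with a conjugacy class of parabolic
subalgebras of $\fm_{\C}$. In particular, $\Psi$ is constant if the monodromy
is finite.
\item[(H3)] The connection is regular, so $\fm$ is also the Lie algebra of the
differential Galois group. Hence it defines a horizontal algebraic subbundle of
$\End V$, intrinsically attached to $(V,\nabla)$, which we also denote by $\fm$.
\end{enumerate}
We put $D=\dim\check D=\dim\fm_xF_x$, and we let $\rho$ be the generic rank of
$d\Psi$.

\begin{lemma}\label{as}
Suppose that $Z$ is affine. Let $b\in Z$ be the base point, and let
$\Xi\subset\check D$ be a closed algebraic subset with $\dim\Xi<D-\rho$. Then
the ideal of $\widehat{\cO}_{Z,b}$ generated by the pullbacks under $\Psi$ of
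the local equations of $\Xi$ contains a nonzero regular function on $Z$.
\end{lemma}

{\it Proof}. Let $\Gamma\subset Z\times\check D$ be the graph of the
multivalued period map, and $\Theta\subset Z\times \check D$ an algebraic
subvariety. By \cite[Theorem 1.1]{bt}, an irreducible analytic component $U$ of
$\Theta\cap\Gamma$ with $\codim U<\codim\Theta+\codim\Gamma$ projects into a
proper algebraic subvariety of $Z$. Take $\Theta=Z\times\Xi'$, where $\Xi'$ is
a component of $\Xi$. Near a general point, $U$ contains the fibre of $\Psi$
through that point, so $\dim U\geq\dim Z-\rho$. Therefore
$$
\codim U\leq D+\rho<2D-\dim\Xi\leq\codim\Theta+\codim\Gamma\, .
$$
The germ $\Psi^{-1}(\Xi)$ at $b$ has finitely many components, so some nonzero
regular function vanishes on it. By the analytic Nullstellensatz, a power of
this function lies in the ideal. \qed

\medskip
Write $\fm=\bigoplus_{a\in A}\fm_a$ as the sum of its $\Q$-simple ideals. We
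shall assume that
\begin{equation}\label{star}
\text{each $\fm_a$ is stable under monodromy.}
\end{equation}
This holds if $\fm$ is simple. It also holds if the monodromy group is neat,
since its Zariski closure is then connected. We have
$\check D=\prod_a\check D_a$ and $\Psi=(\Psi_a)_{a\in A}$, where $\Psi_a$
records the parabolic subalgebra $F^0\fm_a$.

\begin{definition}
Two points of $Z$ are {\it related} if they lie on a connected, locally closed
algebraic subset along which some $\Psi_a$ is locally constant. \qed
\end{definition}

Note that a point at which every $\Psi_a$ is an immersion is related to no
other point.

\begin{definition}
Let $H$ be a vector space of dimension $h$ over an algebraically closed field
of characteristic zero, and let $c\geq0$. A finite family
$(F_i,\fm_i)_{i\in I}$ of flags on $H$ and subspaces of $\End H$ is
{\it $c$-small} if there is one Lie subalgebra $\fh\subset\End H$ that, for
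every $i$, contains a grading of $F_i$ and satisfies
$\dim(\fh F_i\cap\fm_iF_i)\leq c$. \qed
\end{definition}

For flags of fixed types this condition is ${\rm GL}(H)$-invariant, and it is
constructible by Chevalley's theorem.

\begin{lemma}\label{count}
For $i\in I$, let $M_i\subset{\rm GL}(H)$ be an algebraic group with Lie
algebra $\fm_i$, and let $O_i$ be an orbit of $M_i$ in a flag variety. The set
of $(F_i)\in\prod O_i$ such that $(F_i,\fm_i)_{i\in I}$ is $c$-small has
dimension at most $h^4/4+c|I|$.
\end{lemma}

{\it Proof}. The algebras $\fh$ lie in finitely many Grassmannians of $\End H$,
each of dimension at most $h^4/4$. So it is enough to fix $\fh$ and $i$, and to
show that the flags $F\in O_i$ that have a grading in $\fh$ and satisfy
$\dim(\fh F\cap\fm_iF)\leq c$ form a set $\Xi_i$ of dimension at most $c$.

The gradings of flags of the given type form a conjugacy class $E$ in $\End H$,
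and the map $\eta\mapsto F(\eta)$ on $E$ is equivariant. If $\eta\in E\cap\fh$,
then ${\rm ad}\,\eta$ is semisimple and preserves $\fh$. Hence
$$
T_\eta(E\cap\fh)\subset[\End H,\eta]\cap\fh=[\fh,\eta]\, .
$$
The differential of $\eta\mapsto F(\eta)$ maps $[\fh,\eta]$ onto $\fh F(\eta)$.
By generic smoothness, the tangent space at a general point $F$ of any
component of $\Xi_i$ is therefore contained in $\fh F$. It is also contained in
$T_FO_i=\fm_iF$, so its dimension is at most $c$. \qed

\section{Frobenius conjugates}
We fix the following data for this section and \S 5. Let $\cS$ be a smooth
separated $\zp$-scheme of finite type, and let
$\pi:{\mathcal X}\rightarrow\cS$ be smooth and projective, with fibres $X_x$.
Let $K$ be a finite extension of $\qp$ with $q=p^s$ residue classes, and let
$Z\subset\cS_K$ be a smooth, geometrically connected, locally closed subvariety.
Let $V$ be the relative de Rham cohomology of $\pi$ in some degree $w$, on the
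generic fibre of $\cS$.

We also fix an isomorphism of fields $\iota:\cp\simeq\C$. Through it, the
notation of \S 2 applies to $\V=R^w\pi_*\Z/{\rm torsion}$ on $Z$, and we assume
(\ref{star}). Finally, let $\tau\in\Gal(\overline K/K)$ be a lift of the
$q$-power Frobenius, extended to $\cp$ by continuity.

Put $K_0=R[1/p]\subset\cp$. A point $x\in Z(\cp)$ is {\it $e$-integral} if it
lies in $\cS(\cO_L)$ for a field $L$ with $[L:K_0]\leq e$. For such a point let
$$
E_x=H^w_{\text{\rm \'et}}(X_{x,\cp},\qp)\, ,\qquad
H_x=H^w_{\rm cris}(X_{\bar x}/R)[1/p]\, ,
$$
where $\bar x$ is the reduction of $x$. We use two results.
\begin{enumerate}
\item[(C1)] The representation $E_x$ of $\Gal(\overline L/L)$ is crystalline.
There are functorial isomorphisms ${\bf D}_{\rm cris}(E_x)=H_x$, compatible
with Frobenius, and
${\bf D}_{\rm dR}(E_x)\otimes_L\cp=H_x\otimes_{K_0}\cp=V_x$, compatible with
the filtration \cite{bo,fa89,tsuji}.
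\item[(C2)] The bundle $V$ comes from a convergent $F$-isocrystal with fibres
$H_x$ \cite[\S\S 2--3]{og}. Explicitly, let $\cS_1\subset\cS$ be an affine open,
and $\psi$ a lift of Frobenius to its $p$-adic completion. On the rigid generic
fibre there is a horizontal isomorphism $\psi^*V\simeq V$. On the tube of the
diagonal, the Taylor series of $\nabla$ converges to a horizontal isomorphism
between the two pullbacks of $V$. On crystalline cohomology of the fibres,
these induce pullback by the relative Frobenius and the identity, respectively.
\end{enumerate}

The Lie algebra $\fh_x^{\text{\rm \'et}}$ of the image of $\Gal(\overline L/L)$
is a subrepresentation of $\End E_x$. We set
$$
\fh_x={\bf D}_{\rm cris}(\fh_x^{\text{\rm \'et}})\otimes_{K_0}\cp\subset\End V_x\, ,
\qquad \kappa(x)=\dim(\fh_xF_x\cap\fm_xF_x)\, .
$$
The Lie algebra $\fh_x$ does not change when $L$ is enlarged.

\begin{definition}
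An $e$-integral point $x$ is {\it $p$-atypical} if $\kappa(x)+\rho<D$. \qed
\end{definition}

Given $\cS_1$, $\psi$, $e$ and $N$, consider the affinoid domain
\begin{equation}\label{tube}
T=\{(x_0,\ldots,x_{N-1})\in\cS_1(\cO_{\cp})^N:\,
x_i\equiv\psi^{si}(x_0)\ \text{mod $p^{1/e}$ for all $i$}\}\, .
\end{equation}
Composing the isomorphisms in (C2), we obtain horizontal isomorphisms
$$
\theta_i:\pr_i^*V\rightarrow\pr_0^*V
$$
of vector bundles on $T$.

\begin{lemma}\label{frob}
Let $x\in Z(\cp)\cap \cS_1(\cO_{\cp})$ be $e$-integral, and put
$\tilde x=(x,\tau x,\ldots,\tau^{N-1}x)$. Then:
\begin{enumerate}
\item $\tilde x\in T$.
\item At $\tilde x$, the isomorphism $\theta_i$ carries $\fh_{\tau^ix}$ onto $\fh_x$.
\item $\fh_x$ contains a grading of $F_x$.
\item $\kappa(\tau x)=\kappa(x)$.
\end{enumerate}
\end{lemma}

{\it Proof}. Let $t\in\cO(\cS_1)$. Modulo $p^{1/e}$, the value $t(x)$ is
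congruent to a Teichm\"uller representative $\omega$. Hence
$t(\tau^ix)\equiv\omega^{q^i}\equiv t(x)^{q^i}\equiv t(\psi^{si}x)$, which
gives (1).

The restriction of $\tau^i$ to $K_0$ is $\phi^{si}$. By transport of structure,
$$
H_{\tau^ix}=H_x\otimes_{K_0,\phi^{si}}K_0\, ,\qquad
{\bf D}_{\rm cris}(\fh^{\text{\rm \'et}}_{\tau^ix})=
{\bf D}_{\rm cris}(\fh^{\text{\rm \'et}}_{x})\otimes_{K_0,\phi^{si}}K_0\, .
$$
By (C2), $\theta_i$ is at $\tilde x$ the linearization of the $si$-th power of
the crystalline Frobenius of $H_x$. Since
${\bf D}_{\rm cris}(\fh_x^{\text{\rm \'et}})$ is stable under conjugation by
Frobenius, (2) follows.

The residue field of $L$ is algebraically closed. By Sen's theorem \cite{sen},
the operator that defines the Hodge--Tate grading of $E_x\otimes\cp$ lies in
$\fh^{\text{\rm \'et}}_x\otimes\cp$. It is Galois invariant, so it gives an
element of ${\rm gr}^0\fh_x$ that acts as $j$ on ${\rm gr}^jV_x$ for every $j$.
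Any lift $\eta\in F^0\fh_x$ of this element is annihilated by
$\prod_j(\eta-j)$, where $j$ runs over the jumps of $F_x$. So $\eta$ is
semisimple, and it is a grading of $F_x$. This proves (3).

Finally, $\tau$ induces a semilinear isomorphism $V_x\rightarrow V_{\tau x}$
that respects $F$ and $\fh$. It respects $\fm$ by (H3), because $(V,\nabla)$ is
defined over $K$. This proves (4). \qed

\begin{remark}
Suppose that $\cS$ is the affine line, $\psi(t)=t^p$, $K=\qp$ and $e=1$.
Functions on $T$ are, up to a constant factor, restricted power series in $x_0$
and the $(x_i-x_0^{p^i})/p$. Their values at $\tilde x$ are therefore
restricted power series in $x,\d x,\ldots,\d^{N-1}x$. In this sense, the
equations on $T$ that appear in \S 5 are arithmetic differential equations of
order $N-1$. \qed
\end{remark}

\section{Subvarieties of $Z^N$}
We return to the complex setting of \S 2, and we assume (\ref{star}). Given
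$A'\subset A$, let $\fm'$, $\check D'$ and $\Psi'$ be the parts of $\fm$,
$\check D$ and $\Psi$ indexed by $A'$. Let $D'=\dim\check D'$, and let $\rho'$
be the generic rank of $d\Psi'$.

Let $U'\subset Z$ be the Zariski open set where $d\Psi'$ has rank $\rho'$. For
$x\in U'$, the germ of $\Psi'$ at $x$ has as its image a germ of submanifold
$\Lambda_x$ in a Grassmannian of $\fm'_x$. We write $x\approx y$ if some
isomorphism of complex Lie algebras $\fm'_x\rightarrow\fm'_y$ carries
$\Lambda_x$ onto $\Lambda_y$. The next lemma is a variant of the argument on
infinitesimal symmetries in Gromov's theory of rigid geometric structures
\cite{gro}.

\begin{lemma}\label{rigid}
If $\rho'<D'$, there are a dense Zariski open set $U\subset U'$ and an integer
$N_0$ such that, among any $N_0+1$ mutually $\approx$-equivalent points of $U$,
two are related.
\end{lemma}

{\it Proof}. Consider the variety of triples $(x,y,\alpha)$, where $x,y\in U'$
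and $\alpha:\fm'_x\rightarrow\fm'_y$ is a Lie algebra isomorphism. The jet of
$\Lambda_x$ of any order is computed algebraically from $\nabla$ and $F$. So it
is a Zariski closed condition that $\alpha$ match the jets of $\Lambda_x$ and
$\Lambda_y$ of a given order. Intersecting over all orders, we see that the
triples with $\alpha(\Lambda_x)=\Lambda_y$ form a closed algebraic subset
${\mathcal P}$. Thus $\approx$ is a constructible equivalence relation.

By elimination of imaginaries \cite[\S 3.2]{mar}, its classes are the fibres of
a constructible map $u$. We choose a dense open $U\subset U'$ on which $u$ is a
smooth morphism onto a smooth variety $Q$, and a locally trivial topological
fibration \cite[Corollaire 5.1]{ver}. Let $N_0$ be the number of connected
components of a fibre. It is enough to prove that on each such component $Y$
some $\Psi_a$ is locally constant.

The image of $\pi_1(Y)$ in $\pi_1(U)$ is the kernel of
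$\pi_1(U)\rightarrow\pi_1(Q)$, so it is normal. Hence the monodromy algebra of
the local system $\fm'|_Y$ is a rational ideal of $\fm'$. If this ideal does
not contain some $\fm_a$ with $a\in A'$, then $\fm_a|_Y$ has finite monodromy,
and $\Psi_a$ is locally constant on $Y$ by (H2). So suppose that the ideal is
all of $\fm'$. We show that $\rho'=D'$, contrary to the hypothesis.

View $\Psi'$ as a map from the universal cover of $U'$ to $\check D'$. Let
$\fs\subset\fm'_{\C}$ be the space of elements whose vector field on
$\check D'$ takes, at every point $\Psi'(y)$, a value in the image of
$d\Psi'_y$. By analytic continuation, it suffices to test this for $y$ in a
nonempty open set. The space $\fs$ is stable under monodromy, so it is an
ideal. Write $\fm'_{\C}=\fs\oplus{\mathfrak t}$, and accordingly
$\check D'=\check D_{\fs}\times\check D_{\mathfrak t}$.

We claim that the $\check D_{\mathfrak t}$-component of $\Psi'$ is locally
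constant on $Y$. Fix $x\in Y$. The triples $(x,y,\alpha)\in{\mathcal P}$ with
$y\in Y$ form an algebraic set that maps onto $Y$. By generic smoothness, this
map has a holomorphic section $y\mapsto\alpha(y)$ near a general point
$y_0\in Y$. Trivialize $\fm'$ near $y_0$ by the connection, and put
$$
g(y)=\alpha(y)\alpha(y_0)^{-1}\in{\rm Aut}(\fm'_{\C})\, .
$$
Let $\Lambda$ be a small submanifold representing $\Lambda_{y_0}$. Then
$g(y_0)=1$, and $g(y)$ carries the germ of $\Lambda$ at $\Psi'(y_0)$ to its
germ at $\Psi'(y)$. By the identity theorem, for all $y$ near $y_0$, $g(y)$
maps a fixed connected neighbourhood of $\Psi'(y_0)$ in $\Lambda$ into
$\Lambda$. All derivations of $\fm'_{\C}$ are inner, so differentiating at $y_0$
gives $dg(T_{y_0}Y)\subset\fs$. Since $\Psi'(y)=g(y)\Psi'(y_0)$, the space
$d\Psi'(T_{y_0}Y)$ is tangent to the factor $\check D_{\fs}$. This proves the
claim.

By the claim, the parabolic subalgebra $F^0\fm'\cap{\mathfrak t}$ of
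${\mathfrak t}$ is horizontal along $Y$. The monodromy algebra of $Y$ is $\fm'$,
so this subalgebra is an ideal, and hence equals ${\mathfrak t}$. Thus
$\check D_{\mathfrak t}$ is a point, and the vector fields in $\fs$ span every
tangent space of $\check D'$. By the definition of $\fs$, this gives
$\rho'=D'$. \qed

\medskip
Let $B\subset Z^N$ be an irreducible, locally closed subvariety, and let
$I\subset\{0,\ldots,N-1\}$. On the smooth locus of $B$ we have the variation
$\V_I=\bigoplus_{i\in I}\pr_i^*\V$. We denote by $\Psi_I$, $\check D_I$, $D_I$
and $\rho_I$ the objects attached to it in \S 2.

\begin{lemma}\label{mono}
For every $r\geq1$ there is an $N$, depending only on $r$ and $(Z,\V)$, with the
following property. Suppose that $B\subset Z^N$ dominates every factor, and
that the points of $B$ with pairwise unrelated coordinates are Zariski dense in
$B$. Then there is a set $I$ of $r$ indices such that
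$$
D_I-\rho_I\geq r(D-\rho)\, .
$$
\end{lemma}

{\it Proof}. Let $N_1\geq\max(r,3)$ exceed all the integers $N_0$ that Lemma
\ref{rigid} provides as $A'$ varies. By Ramsey's theorem, we can choose $N$ so
that every colouring of the pairs from $\{0,\ldots,N-1\}$ by subsets of
$A\times A$ has a monochromatic set of size $N_1$. We may assume that $B$ is
smooth.

Let $\fm_B\subset\bigoplus_{i}\pr_i^*\fm$ be the monodromy algebra of
$\bigoplus_i\pr_i^*\V$. Since $\pr_i$ is dominant, the image of $\pi_1(B)$ has
finite index in $\pi_1(Z)$, so $\fm_B$ maps onto each $\pr_i^*\fm$. As $\fm_B$
is semisimple, for each pair $(a,i)$ exactly one $\Q$-simple ideal of $\fm_B$
maps isomorphically onto $\pr_i^*\fm_a$, and the others map to zero. Write
$(a,i)\sim(b,j)$ if the two pairs determine the same ideal. In that case, (H1)
shows that the resulting isomorphism of Lie algebras
\begin{equation}\label{link}
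\pr_i^*\fm_a\simeq\pr_j^*\fm_b
\end{equation}
is horizontal and respects the Hodge filtrations. Surjectivity onto
$\pr_i^*\fm$ shows that $(a,i)\sim(b,i)$ only if $a=b$.

Give the pair $i<j$ the colour $\{(a,b):(a,i)\sim(b,j)\}$, and let $J$ be a
monochromatic set of size $N_1$. Suppose that $(a,b)$ belongs to its colour,
and take $i<j<l$ in $J$. Then $(b,j)\sim(a,i)\sim(b,l)$, so $(b,b)$ belongs to
the colour. Hence $(b,i)\sim(b,j)\sim(a,i)$, and $a=b$. So there is a subset
$A'\subset A$ such that, for distinct $i,j\in J$,
\begin{equation}\label{classes}
(a,i)\sim(b,j)\quad\text{if and only if}\quad a=b\in A'\, .
\end{equation}

Suppose that $\rho'<D'$, and let $U$ be as in Lemma \ref{rigid}. Choose
$(x_i)\in B$ with pairwise unrelated coordinates in $U$, at which all the
$\pr_i$ are submersions. For $i,j\in J$, the sum over $A'$ of the isomorphisms
(\ref{link}) identifies the germs of $\Psi'\circ\pr_i$ and $\Psi'\circ\pr_j$.
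It therefore carries $\Lambda_{x_i}$ onto $\Lambda_{x_j}$. So the $x_i$ with
$i\in J$ are mutually $\approx$-equivalent, and two of them are related. This
is a contradiction.

Thus $\rho'=D'$; the case $A'=\emptyset$ is included here. Let $I\subset J$ have
$r$ elements. By (\ref{classes}), the monodromy algebra of $\V_I$ is the sum of
one copy of $\fm_a$ for each $a\in A'$ and $r$ copies for each $a\notin A'$.
Hence
$$
D_I=D'+r(D-D')\, .
$$
At a general point of $B$, a vector in the image of $d\Psi_I$ consists of $r$
vectors in the image of $d\Psi$ whose $A'$-components correspond under
(\ref{link}). So $\rho_I\leq\rho'+r(\rho-\rho')$. Subtracting, and using
$\rho'=D'$, we get the result. \qed

\section{The local theorem}
We use the data fixed in \S 3.

\begin{theorem}\label{local}
There is an integer $N$, depending only on the complex variety $Z$ and the
variation $\V$, such that the following hold for every $e\geq1$.
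\begin{enumerate}
\item The $e$-integral $p$-atypical points $x$ for which
$x,\tau x,\ldots,\tau^{N-1}x$ are pairwise unrelated are not Zariski dense in
$Z$.
\item Suppose that every $\Psi_a$ is generically an immersion. Then, outside a
proper closed subset of $Z$, every $e$-integral $p$-atypical point satisfies
$\tau^fx=x$ for some $1\leq f<N$.
\end{enumerate}
\end{theorem}

{\it Proof}. Let $Z_1$ be the closed set where some $\Psi_a$ is not an
immersion. If $x$ is outside $\bigcup_{i<N}\tau^{-i}Z_1$, two of the points
$\tau^ix$, $0\leq i<N$, are related only if they are equal. So (2) follows
from (1).

To prove (1), we may assume that $c=D-\rho-1\geq0$, since otherwise no point is
$p$-atypical. Put $r=h^4$, and let $N$ be given by Lemma \ref{mono}. Suppose
that the set $\Sigma$ of points described in (1) is Zariski dense. Passing to a
dense subset, we may assume that $\Sigma\subset\cS_1(\cO_{\cp})$ for one affine
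open $\cS_1$. Let $T$ be the affinoid (\ref{tube}) over $\cp$. By Lemma
\ref{frob}, it contains $\tilde x$ for all $x\in\Sigma$.

The ring $\cO(T)$ is Noetherian, so the closure of the set of these points in
${\rm Spec}\,\cO(T)$ has finitely many irreducible components. For one of them,
say $W$, the points $x$ with $\tilde x\in W$ are Zariski dense in $Z$. We
replace $\Sigma$ by this subset, and give $W$ its reduced structure. Then
$\cO(W)$ is an affinoid domain, and the points $\tilde x$ are dense in its
spectrum.

Let $\overline B$ be the algebraic Zariski closure of the points $\tilde x$ in
$\cS_{1,\cp}^N$. Then
\begin{equation}\label{inj}
\cO(\overline B)\rightarrow\cO(W)\ \text{is injective.}
\end{equation}
In particular $\overline B$ is irreducible. Let $B$ be a smooth, dense, principal
open subset of $\overline B$ contained in $Z^N$. It dominates every factor,
because $Z$ is defined over $K$ and so each $\tau^i\Sigma$ is dense in $Z$. By
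Lemma \ref{mono}, there is a set $I$ of $r$ indices with
\begin{equation}\label{big}
D_I-\rho_I\geq r(c+1)\, .
\end{equation}

For a point $y=(y_i)$ of $W$ lying over $B$, consider the family
\begin{equation}\label{family}
(\theta_iF_{y_i},\,\theta_i\fm_{y_i}\theta_i^{-1})_{i\in I}
\end{equation}
of flags on $V_{y_0}$ and subspaces of $\End V_{y_0}$. If $y=\tilde x$ with
$x\in\Sigma$, this family is $c$-small: by Lemma \ref{frob}, (2)--(4), we can
take $\fh=\fh_x$. After trivializing $\pr_0^*V$ on a dense open subset of
${\rm Spec}\,\cO(W)$, the family (\ref{family}) is given by a morphism to a
product of flag varieties and Grassmannians. Smallness is a constructible
condition, and it holds on a dense set. Hence it holds on a dense open subset
$W^\circ$ of ${\rm Spec}\,\cO(W)$ lying over $B$. Fix a closed point
$b=(b_i)\in W^\circ$.

Let $\Xi\subset\check D_I$ be the Zariski closure of the set of
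$(F_i)_{i\in I}\in\check D_I$ such that
$(\theta_{i,b}F_i,\theta_{i,b}\fm_{b_i}\theta_{i,b}^{-1})_{i\in I}$ is
$c$-small. The variety $\check D_I$ is contained in the product of the orbits
$M\cdot F_{b_i}$. So Lemma \ref{count} and (\ref{big}) give
$$
\dim\Xi\leq h^4/4+cr<r(c+1)\leq D_I-\rho_I\, .
$$
By Lemma \ref{as}, applied to $\V_I$ on $B$, there is a nonzero $f\in\cO(B)$ in
the ideal of $\widehat{\cO}_{B,b}$ generated by the series $\xi\circ\Psi_I$,
where $\xi$ runs over local equations of $\Xi$.

The horizontal frames of the bundles $\pr_i^*V$ at $b$ are formal power series
with coefficients in $\cp$, determined by $\nabla$. They converge in a
$p$-adic neighbourhood of $b$, and also, through $\iota$, in a complex one. So
the series $\Psi_I$ also defines a $p$-adic analytic map from a neighbourhood of
$b$ in $B$ to $\check D_I$. In these frames the isomorphisms $\theta_i$ and the
subbundles $\pr_i^*\fm$ are constant, because they are horizontal. The
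smallness of (\ref{family}) therefore shows that $\Psi_I(y)\in\Xi$ for all
$y\in W$ that are $p$-adically close to $b$.

Since $W$ is reduced, the series $\xi\circ\Psi_I$ map to zero in
$\widehat{\cO}_{W,b}$, and hence so does $f$. The localization of the Noetherian
domain $\cO(W)$ at $b$ injects into its completion $\widehat{\cO}_{W,b}$. So $f$
is zero in the fraction field of $\cO(W)$, which contradicts (\ref{inj}). \qed

\begin{remark}\label{sharp}
The alternative $\tau^fx=x$ cannot be removed. Let $p\equiv3$ mod $4$, and
consider the product of two Legendre curves with parameters $\lambda_1$ and
$\lambda_2$, over the line $\lambda_1+\lambda_2=-2$. The two families
degenerate at different finite points, so $M={\rm SL}_2\times{\rm SL}_2$, $D=2$
and $\rho=1$. At $x=(-1+pu,-1-pu)$, with $u\in\zp$, both curves have Frobenius
trace zero. By \cite{honda}, their formal groups are isomorphic to that of
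$y^2=t^3-t$, which has complex multiplication. So $\fh_x$ is abelian. It
contains a grading of $F_x$, hence it preserves $F_x$, and $\kappa(x)=0$. Thus a
whole disc of $\zp$-points is $p$-atypical. This is the phenomenon of
\cite{brs}: over $\zp$, an arithmetic differential equation can hold on a disc
without holding identically. \qed
\end{remark}

\section{Proofs of Theorems \ref{main}, \ref{tower} and \ref{hyper}}

{\it Proof of Theorem \ref{main}}. A point $Z$ has no atypical points, so we
assume that $\dim Z>0$. We replace $Z$ by its smooth locus, and let $\V$ be the
first cohomology of the universal abelian scheme. Since $n\geq3$, the monodromy
group is neat and (\ref{star}) holds. The map $\Psi$ is an immersion, so
$\rho=\dim Z$.

Every $\Psi_a$ is generically an immersion. If $G^{\rm ad}$ is $\Q$-simple,
this is because $\fm$ is then simple, by (H1). If $Z$ is a curve, we need only
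see that $\Psi_a$ is not constant. If it were, the parabolic subalgebra
$F^0\fm_a$ would be an ideal, so $\fm_a$ would be of type $(0,0)$. The
monodromy on $\fm_a$ would then preserve a lattice and a definite form, and so
be finite, which is absurd.

Let $N$ be the integer of Theorem \ref{local} for $(Z_{\C},\V)$. The place $v$
gives an embedding $\qb\subset\cp$, and we choose $\iota$ to extend the given
inclusion $\qb\subset\C$. We take $\cS=\cA_{g,n}\otimes\zp$ and $K=k_v$. A
point $x$ with good reduction at $v$ and $e_v(x)\leq e$ is $e'$-integral, where
$e'=e[K:\qp]$. If $\tau^fx=x$, then $f_v(x)$ divides $f$. By Theorem
\ref{local}, (2), it remains to show that if such an $x$ is atypical, then it
is $p$-atypical.

Let $\fg$ be the Lie algebra of $G$, and $\fg_x\subset\fg$ that of the
Mumford--Tate group at $x$. Let $Y\subset S$ be a special subvariety through $x$
with $\dim Y+\dim Z<\dim S$. Then
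$$
\dim\fg F_x=\dim S\, ,\qquad\dim\fg_xF_x\leq\dim Y\, .
$$
The variation attached to a faithful representation of $G/M$ has trivial
monodromy, so it is constant by (H2). Its Mumford--Tate group at $x$ is
therefore all of $G/M$, that is, $\fg_x+\fm=\fg$. It follows that
\begin{equation}\label{defect}
\dim(\fg_xF_x\cap\fm_xF_x)=\dim\fg_xF_x+D-\dim S<D-\dim Z\, .
\end{equation}

Hodge classes on abelian varieties are absolute \cite{de82}, so
$\fh_x^{\text{\rm \'et}}\subset\fg_x\otimes\qp$. By Blasius's theorem \cite{bl},
the $p$-adic de Rham comparison isomorphism matches the \'etale and de Rham
components of every Hodge class on an abelian variety over $\qb$. We apply this
to the class that spans the top exterior power of $\fg_x$. It shows that the
comparison matches $\fg_x\otimes\qp$ with the de Rham realization of $\fg_x$.
Hence $\iota(\fh_x)\subset\fg_x\otimes\C$, and (\ref{defect}) gives
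$\kappa(x)+\rho<D$. \qed

\medskip
{\it Proof of Theorem \ref{tower}}. After replacing $k$ by a finite extension
inside $L$, we may assume that $\Pi=\Gal(L/k)$ is a pro-$\ell$ group. We
enlarge $P$ to contain the archimedean places and those dividing $n$. By the
Hermite--Minkowski theorem, $k$ has only finitely many extensions of degree
$\ell$ unramified outside $P$. So $\Pi$ is topologically finitely generated.

Let $N$ be as in Theorem \ref{main}, and let $\Pi'$ be the closed subgroup
generated by all $N!$-th powers. A finitely generated pro-$\ell$ group of finite
exponent is finite, by Zelmanov's theorem \cite{zel}. So $\Pi'$ is open, hence
finitely generated, and its Frattini subgroup $\Pi''$ is open and normal in
$\Pi$. By Chebotarev's theorem, there are finitely many places
$v_1,\ldots,v_t$ of $L$, not above $P$, whose Frobenius elements
$\sigma_1,\ldots,\sigma_t$ represent all of $\Pi/\Pi''$. The elements
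$\sigma_j^{N!}$ generate $\Pi'/\Pi''$, so they generate $\Pi'$ topologically.

Apply Theorem \ref{main}, with $e=1$, to an extension of each $v_j$ to $\qb$.
Outside a proper closed subset of $Z$, each of the points $x$ in question has
$f_{v_j}(x)<N$ for all $j$. It is then fixed by every $\sigma_j^{N!}$, and so
is defined over the number field $L^{\Pi'}$. By Faltings's theorem
\cite{fa83}, only finitely many points of $\cA_{g,n}$ over this field have good
reduction outside $P$. \qed

\medskip
{\it Proof of Theorem \ref{hyper}}. Let $\cS$ be the space of smooth
hypersurfaces of degree $d$ in ${\mathbb P}^{2m+1}$ over $\zp$. Take $K=\qp$,
$Z=\cS_K$, $w=2m$ and $e=1$. The complex variation $(Z,\V)$ does not depend on
$p$, so neither does the integer $N$ of Theorem \ref{local}.

Let ${\mathcal J}$ be the Jacobian ring of a smooth hypersurface. By Griffiths's
theory \cite[Chapter 6]{voi}, the primitive Hodge numbers are
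$h^{2m-j,j}=\dim{\mathcal J}_{(j+1)d-2m-2}$. Moreover, the kernel of $d\Psi$ is
everywhere the tangent space to the orbit of the projective linear group, and
$\rho=\dim{\mathcal J}_d$. The orbits all have the same dimension, so they are
closed in $Z$. The monodromy is infinite, as $\rho>0$. Hence $\fm$ is the
orthogonal Lie algebra of the primitive cohomology \cite[4.4.1]{de80}, which
is simple. It follows that related points are projectively equivalent.

By Theorem \ref{local}, (1), it is now enough to show that a point $x$ whose
fibre carries a cycle as in the statement is $p$-atypical. We may take the
cycle to be defined over a finite extension of $K_0$. The primitive part of its
class spans a line in $E_x$, on which an open subgroup of the Galois group acts
as on $\qp(-m)$. By (C1), we obtain a primitive vector $\gamma\in F^mV_x$, with
$\gamma\notin F^{m+1}V_x$, that spans a line stable under $\fh_x$. Consider the
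linear map
$$
\End V_x/F^0\End V_x\rightarrow V_x/F^mV_x\, ,\qquad\xi\mapsto\xi\gamma\, .
$$
It vanishes on $\fh_xF_x$. Its restriction to $\fm_xF_x$ is surjective: in
primitive cohomology we have $\fm_x\gamma=\gamma^\perp$, and
$\gamma^\perp+F^m$ is the whole space because
$\gamma\notin(F^m)^\perp=F^{m+1}$. Therefore
$$
D-\kappa(x)\geq\dim V_x/F^mV_x\geq
\dim{\mathcal J}_{md-2m-2}+\dim{\mathcal J}_{(m-1)d-2m-2}\, .
$$
Since $m\geq2$ and $d\geq6$, we have $(m-1)d-2m-2\geq0$, and hence
$md-2m-2\geq d$. The Hilbert function of the complete intersection
${\mathcal J}$ is nondecreasing up to the middle degree $(m+1)d-2m-2$. So the
right hand side is at least $\dim{\mathcal J}_d+1=\rho+1$, and $x$ is
$p$-atypical. \qed

\end{document}
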